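\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\n}[1]{\langle #1\rangle}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tM}{\widetilde M}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\inte}{\mathrm{int}}

\title[The convection-diffusion equation with local data]{Recovery of time-dependent coefficients for the convection-diffusion equation on arbitrary compact manifolds from one boundary patch}
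\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every compact connected Riemannian manifold with boundary, the Dirichlet-to-Neumann map on an arbitrary nonempty open part of the boundary determines the time-dependent convection term and density coefficient of the convection-diffusion equation up to gauge. No product structure, ray transform, or data at the initial and final times is needed, and the dimension is arbitrary. For smooth real coefficients, the same measurements also determine the manifold and a time-dependent metric, up to a time-dependent diffeomorphism.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Throughout, $(M,g)$ is a compact connected smooth Riemannian manifold of dimension $n\ge1$ whose boundary is smooth and nonempty. Given $0<T<\infty$, put $Q=(0,T)\times M^{\inte}$ and $\Sigma=(0,T)\times\p M$. The operators $d$ and $d^*$ act in the space variable, and $\n{\cdot,\cdot}_g$ is extended bilinearly to complex one-forms. For a one-form $A(t,x)$, the \emph{convection term}, a function $q(t,x)$, the \emph{density coefficient}, and a smooth function $c(x)>0$, set
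\[
\cL_{c,g,A,q}=c^{-1}\p_t-\Delta_g-\n{A,d\,\cdot}_g+d^*(A\,\cdot)-\n{A,A}_g+q .
\]

Let $\Gamma\subset\p M$ be nonempty and open. If $A\in W^{1,\infty}(Q)$, $q\in L^\infty(Q)$ and $f\in C_0^\infty((0,T)\times\Gamma)$, the problem
\[
\cL_{c,g,A,q}u=0\ \text{ in }Q,\qquad u|_{t=0}=0,\qquad u|_\Sigma=f
\]
has a unique solution in $H^{1,2}:=H^1(0,T;L^2(M))\cap L^2(0,T;H^2(M))$, see \cite{LM}. Our measurement is the local Dirichlet-to-Neumann map
\[
\Lambda^\Gamma_{g,A,q}f=(\p_\nu+\n{A,\nu}_g)u|_{(0,T)\times\Gamma},
\]
where $\nu$ is the outward unit normal. For a nowhere vanishing function $\theta$ one has
\begin{equation}\label{eq:gauge}
\theta^{-1}\cL_{c,g,A,q}\,\theta=\cL_{c,g,\,A+d\theta/\theta,\ q+\p_t\theta/(c\theta)},
\end{equation}
and this change of coefficients preserves the measurement if $\theta=1$ on $(0,T)\times\Gamma$. Our first result says that there is no other obstruction to uniqueness.

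\begin{thm}\label{thm:1}
Let $(M,g)$, $c$, $T$ and $\Gamma$ be as above, and let $A^{(j)}\in W^{1,\infty}(Q)$ and $q_j\in L^\infty(Q)$, $j=1,2$, be complex-valued. Then $\Lambda^\Gamma_{g,A^{(1)},q_1}=\Lambda^\Gamma_{g,A^{(2)},q_2}$ if and only if there is a nowhere vanishing Lipschitz function $\theta$ on $\overline Q$ such that $d\theta\in W^{1,\infty}(Q)$, $\theta=1$ on $(0,T)\times\Gamma$, and
\begin{equation}\label{eq:concl}
A^{(2)}=A^{(1)}+\frac{d\theta}{\theta},\qquad q_2=q_1+\frac{\p_t\theta}{c\,\theta}\qquad\text{in }Q.
\end{equation}
\end{thm}

\begin{rem}
Theorem \ref{thm:1} strengthens the main theorem of Liu and Purohit \cite{LP}. They assume that $n\ge3$, that $M$ is conformally transversally anisotropic (CTA) with connected boundary, that attenuated ray transforms on the transversal manifold are injective, and that the coefficients agree on $\p Q$. Their data consist of arbitrary initial values, Dirichlet values on all of $\Sigma$, final values, and Neumann values near the front face of $\p M$. Under their assumptions, equality of those data implies the hypothesis of Theorem \ref{thm:1}, and \eqref{eq:concl} forces $\theta=1$ on $\p Q$. Then $\Psi=-\int_0^t\p_t\theta/\theta$ vanishes on $\p Q$, $A^{(2)}=A^{(1)}-d\Psi$, and $q_2=q_1-c^{-1}\p_t\Psi$. This is the gauge of \cite{LP}, where it is written in the form it takes for $c=1$.
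\end{rem}

For smooth real coefficients, the geometry need not be known and may depend on time. We now take $c=1$ and $g=g(t)$. Every parabolic operator $\p_t-a^{kl}\p_k\p_l+b^k\p_k+b_0$ with smooth real coefficients has the form $\cL_{1,g,A,q}$. For a family of maps $\Phi_t$ we write $\Phi^*u(t,x)=u(t,\Phi_t(x))$.

\begin{thm}\label{thm:2}
Let $M_1,M_2$ be compact connected smooth manifolds of dimension $n\ge1$ whose boundaries have a common nonempty open subset $\Gamma$. Let $g_j(t)$, $A^{(j)}$, $q_j$ be real and smooth on $[0,T]\times M_j$. Then $\Lambda^\Gamma_{g_1,A^{(1)},q_1}=\Lambda^\Gamma_{g_2,A^{(2)},q_2}$ if and only if there are a smooth family of diffeomorphisms $\Phi_t:M_1\to M_2$, $0<t<T$, and a smooth function $\theta>0$ on $(0,T)\times M_1$ such that $\Phi_t|_\Gamma=\mathrm{Id}$, $\theta=1$ on $(0,T)\times\Gamma$, and
\begin{equation}\label{eq:concl2}
\cL_{1,g_1,A^{(1)},q_1}(\theta\,\Phi^*u)=\theta\,\Phi^*(\cL_{1,g_2,A^{(2)},q_2}u)\qquad\text{for all smooth }u.
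\end{equation}
In particular, $g_1(t)=\Phi_t^*g_2(t)$ for $0<t<T$.
\end{thm}

The first order terms in \eqref{eq:concl2} give
\begin{equation}\label{eq:first}
A^{(1)}+d\theta/\theta=\Phi_t^*A^{(2)}+\tfrac12\big((d\Phi_t)^{-1}\p_t\Phi_t\big)^\flat ,
\end{equation}
and the last term vanishes on $\Gamma$. The ``if'' parts of both theorems therefore follow by substituting $u_1=\theta\Phi^*u_2$, with $\Phi_t=\mathrm{Id}$ in Theorem \ref{thm:1}. The rest of the paper proves the ``only if'' parts.

\begin{rem}
Any two open input and output sets that meet contain a common patch $\Gamma$. They cannot be allowed to be disjoint. Let $M=[0,1]\times Y$ with $Y$ closed, $c=1$, $A=0$, $q_1=x_1$ and $q_2=1-x_1$. Apply the Laplace transform in $t$ and expand in eigenfunctions of $Y$. The map from Dirichlet data on $\{x_1=0\}$ to Neumann data on $\{x_1=1\}$ becomes multiplication by $-1/S_j(1)$, where $S_j''=(\lambda+q_j)S_j$, $S_j(0)=0$, $S_j'(0)=1$. The Wronskian of $S_1(x_1)$ and $S_2(1-x_1)$ is constant, so $S_1(1)=S_2(1)$. However, \eqref{eq:concl} fails. See \cite{DKN} for elliptic examples with disjoint data.
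\end{rem}

We do not treat rough or complex coefficients when the metric is unknown, and we prove no stability estimate.

\subsection{Previous literature}

Problems with time-independent coefficients reduce to inverse spectral problems, see \cite{CK,KKLM}. For time-dependent coefficients in Euclidean domains, exponential solutions were used in \cite{Isakov,ChK} to recover a potential and in \cite{CaK,SV,Buisson} to recover a convection term as well. These results use the whole boundary or a part of it prescribed by the geometry. Feizmohammadi, Kian and Uhlmann \cite[(IP2)]{FKU} asked whether an arbitrary patch determines a bounded time-dependent potential in a Euclidean domain, and they solved the problem linearized at zero. Theorem \ref{thm:1} answers their question, since $A^{(1)}=A^{(2)}$ in \eqref{eq:concl} forces $\theta=1$.

On manifolds, both lower order coefficients were recovered in \cite{MPV} for admissible geometries and in \cite{LP} for CTA manifolds. The recent papers \cite{ZDJ,Zheng} recover a potential from other kinds of partial data, again on CTA or admissible manifolds. Time-dependent principal coefficients were recovered in \cite{Fei} for isotropic and for two-dimensional anisotropic media, from full boundary data and under a condition on the diffusivity. We know of no earlier result for time-dependent coefficients on a general manifold.

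The work closest to ours in method is elliptic. The preprints of OpenAI \cite{OA1,OA2} treat the smooth anisotropic Calder\'on problem from one patch for $n\ge3$, and Chen, Jiang, Liu and Tao \cite{CJLT} treat smooth potentials on a known manifold. We take the overall plan from \cite{OA1}: a common exterior cap, a mixed kernel that solves one equation in each variable, a transfer of solutions over a shrinking radius, and a bootstrap based on the exact transfer of coordinate functions. Division by a nonvanishing solution appears in \cite{CJLT}, and identifying points by the values of solutions goes back to \cite{LLS}. No theorem from these papers is used below.

\subsection{Main ideas of the proof}

Two solutions produced by the same source agree in the exterior cap. By observability, the state of the second at time $s$ then determines the state of the first at time $t>s$. The kernel $F(t,x;s,y)$ of this map is the \emph{mixed heat kernel}. A priori it may grow like $e^{C/(t-s)}$, but it has a Gaussian bound as soon as one of its two points lies where the operators are already known to be equivalent.

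The central step, Theorem \ref{thm:conc}, carries a Gaussian bound across the boundary of that region, with a loss of only $(t-s)^{-1/4}$. It takes the place of the estimates on moving spheres in \cite{OA1}. We use the weight $\exp\big((|x-y|^2/8-R)/(t-s)\big)$, where $R$ is a function of the midpoint, and rescale where the weighted kernel is largest. If $t-s\ll R$ there, a complex combination of the two equations satisfies H\"ormander's subellipticity condition, which gives a contradiction. If $t-s\sim R$, a Liouville theorem gives one. The transfer of solutions is therefore local, and this produces the gauge.

Section \ref{sec:carl} lists the classical estimates that we need. The kernel is constructed in Section \ref{sec:kernel} and estimated in Section \ref{sec:conc}. Section \ref{sec:proof} completes the proofs.

\section{Carleman Estimates}\label{sec:carl}

Call $P$ \emph{admissible} if locally $P=\p_t-a^{kl}\p_k\p_l+b^k\p_k+b_0$, where $a(t,x)$ is smooth, real, symmetric and positive definite, and $b^k,b_0$ are bounded and complex-valued. We use the same word, and the time-reversed statements, when $\p_t$ is replaced by $-\p_t$.

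We use interior regularity freely \cite{LSU}. If $Pu$ is bounded, then $\p_tu,\nabla^2u\in L^p_{\mathrm{loc}}$ for all $p<\infty$. Hence $u$ and $\nabla u$ are continuous, and $u$ is locally Lipschitz for the distance $|x-y|+|t-s|^{1/2}$. If $Pu=0$ in a parabolic cylinder of radius $\varrho\le1$, then $|u|+\varrho|\nabla u|$ at its center is bounded by a constant times the $L^2$ mean of $u$.

Suppose that $P$ and its transpose $P^t$, with respect to a smooth positive density, are admissible on a compact manifold. Let $U(t,s)$ be the Dirichlet evolution operator, $K$ its kernel, and $d_s$ the distance of the metric $a(s,\cdot)^{-1}$. For $x,y$ in a compact subset of the interior,
\begin{equation}\label{eq:gauss}
|K(t,x;s,y)|\le C(t-s)^{-n/2}e^{-d_s(x,y)^2/(5(t-s))}.
\end{equation}
This follows by the method of \cite{Davies}. For small $t-s$, the energy identity bounds the norm of $e^{\kappa d_s(\cdot,y)}U(t,s)e^{-\kappa d_s(\cdot,y)}$ by $e^{(1.1\kappa^2+C)(t-s)}$. One then applies the interior estimate in both variables and optimizes in $\kappa$.

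The next estimate is due to Fursikov and Imanuvilov \cite[Chapter I]{FI}. See \cite{FG} for its dependence on the length of the time interval. It passes from coordinate patches to manifolds by a partition of unity, because the full estimate absorbs first order terms.

\begin{prop}\label{prop:FI}
Let $P$ be admissible on a compact manifold $O$ with boundary, and let $\omega\subset O^{\inte}$ be open, possibly empty. Let $\psi\ge0$ be smooth, with all its critical points in $\omega$. There are $\lambda,\tau_0,S_0,C>0$ such that, for $\tau\ge\tau_0$, $S\le S_0$ and
\[
\varphi=e^{2\lambda\max\psi}-e^{\lambda\psi},\qquad \varpi=\frac{\tau S\varphi(x)}{S^2-(t-t_0)^2},\qquad I=(t_0-S,t_0+S),
\]
one has
\[
\int_{I\times O}e^{-2\varpi}|v|^2\le C\int_{I\times O}e^{-2\varpi}|Pv|^2+C\int_{I\times\omega}\varpi^3e^{-2\varpi}|v|^2
\]
for all $v\in H^{1,2}$ vanishing near $\p O$. If $\psi=0$ on $\p O$, it suffices that $v=0$ on $\p O$. The constants depend on $P$ only through ellipticity, the $C^2$ norm of $a$, and bounds for $b^k,b_0$.
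\end{prop}

Two standard consequences will be needed. First, if $O$ is connected, $\omega\ne\emptyset$, $Pu=0$ and $u=0$ on $\p O$, then
\begin{equation}\label{eq:obs}
\|u(t)\|_{L^2(O)}\le e^{C/(t-s)}\|u\|_{L^2((s,t)\times\omega)}.
\end{equation}
Second, unique continuation holds in the space directions (see also \cite{SS}). That is, if $W$ is open and connected, a solution in $I\times W$ that vanishes on $I\times\omega$ for some nonempty open $\omega\subset W$ vanishes in $I\times W$.

\section{Construction of the Mixed Heat Kernel}\label{sec:kernel}

We prove the two theorems together. \emph{Case I} refers to Theorem \ref{thm:1}, with $M_j=M$ and $g_j=g$, and \emph{Case II} to Theorem \ref{thm:2}. In both cases we assume that the measurements agree and put $P_j=c\,\cL_{c,g_j,A^{(j)},q_j}$.

\subsection{Reduction to interior sources}

We begin with normalizations that preserve the measurements and do not affect the conclusions. Let $(x',x_n)$ be boundary normal coordinates.

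In Case I we arrange that $\n{A^{(j)},\nu}_g=0$ on $\Sigma$. To do so, apply \eqref{eq:gauge} with $\theta=e^\Psi$, where near the boundary $\Psi$ is $x_n$ times the mollification of $\n{A^{(j)},\nu}_g$ in $(t,x')$ at scale $x_n$. This $\Psi$ lies in $W^{2,\infty}(Q)$.

In Case II, a time-dependent diffeomorphism that fixes the boundary pointwise makes the boundary normal coordinates independent of $t$. A smooth gauge equal to one on the boundary then removes the coefficient of $\p_n$. Thus, near $\Gamma$,
\[
P_j=\p_t-\p_n^2-a_j'(\p_{x'},\p_{x'})+b_j\cdot\p_{x'}+b_{0j},
\]
and the measured trace is $(-\p_n+k_j)u$ with $k_j$ smooth. The next lemma is a parabolic version of the boundary determination in \cite{LU}.

\begin{lem}\label{lem:jets}
In Case II, $k_1=k_2$, and the coefficients of $P_1$ and $P_2$ have the same Taylor series at $(0,T)\times\Gamma$.
\end{lem}

\begin{proof}
Use the boundary value $\chi(t,x')e^{i(\tau t/h^2+\xi\cdot x'/h)}$, where $\tau>0$, $\xi\in\R^{n-1}$, $h\to0$, and $\chi$ is a cutoff. Conjugate by the exponential and put $x_n=hy$. Then $h^2P_j\sim\sum h^lP_j^{(l)}$ with
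\[
P_j^{(0)}=\lambda_j^2-\p_y^2,\qquad \lambda_j^2=i\tau+a_j'(\xi,\xi)|_{x_n=0},\qquad \Re\lambda_j>0 .
\]
There is a formal solution $\sum h^lu_j^{(l)}$ in which $u_j^{(0)}=\chi e^{-\lambda_jy}$ and each later term is $e^{-\lambda_jy}$ times a polynomial in $y$ vanishing at $0$. By the $H^{1,2}$ estimate for the Dirichlet problem, it gives the full expansion of the measured trace. The leading term shows that $\lambda_1=\lambda_2=:\lambda$.

Write $[\,\cdot\,]$ for the difference of corresponding coefficients at $x_n=0$, and omit derivatives of negative order. Let $l\ge1$, and suppose that $[\p_n^ia']$, $[\p_n^{i-1}b]$ and $[\p_n^{i-2}b_0]$ vanish for $i<l$, and that $[k]=0$ if $l\ge2$. Then $v=u_1^{(l)}-u_2^{(l)}$ solves $(\lambda^2-\p_y^2)v=-\chi De^{-\lambda y}$, where
\[
D=\frac{y^l}{l!}[\p_n^la'](\xi,\xi)+\frac{iy^{l-1}}{(l-1)!}[\p_n^{l-1}b]\cdot\xi+\frac{y^{l-2}}{(l-2)!}[\p_n^{l-2}b_0].
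\]
Hence $-\p_yv|_{y=0}=\chi\int_0^\infty De^{-2\lambda y}dy$, and equality of the traces gives
\[
\frac{[\p_n^la'](\xi,\xi)}{(2\lambda)^{l+1}}+\frac{i[\p_n^{l-1}b]\cdot\xi}{(2\lambda)^{l}}+\frac{[\p_n^{l-2}b_0]}{(2\lambda)^{l-1}}=0,
\]
with $[k]$ as the last numerator when $l=1$. Varying $\tau$ shows that each numerator vanishes, which completes the induction.
\end{proof}

Choose a small nonzero $\chi_0\in C_0^\infty(\Gamma)$ with $\chi_0\ge0$, and put $\Gamma_0=\{\chi_0>0\}$. Enlarge $M_j$ to $\tM_j$ by moving its boundary to $x_n=-\chi_0(x')$. Write
\[
W_0=\{-\chi_0<x_n<0\},\qquad \tQ_j=(0,T)\times\tM_j^{\inte}.
\]
We extend the operators so that $P_1=P_2$ over $W_0$. In Case I, extend $g,c$ smoothly and $A^{(j)},q_j$ by zero. Our normalization keeps $d^*A^{(j)}$ bounded. In Case II, Lemma \ref{lem:jets} allows a common smooth extension. Fix smooth positive densities $\mu_j$ on $\tM_j$ that agree on $W_0$, and everywhere in Case I. Then $P_j$ and $P_j^t$ are admissible. Let $U_j$ and $K_j$ be the corresponding evolution operators and kernels.

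Fix a ball $\omega\Subset W_0$. From now on $f$ denotes a \emph{source} in $C_0^\infty((0,T)\times\omega)$, and $u_j^f$ solves $P_ju=f$ in $\tQ_j$ with zero initial and boundary values. We claim that
\begin{equation}\label{eq:sts}
u_1^f=u_2^f\quad\text{in }(0,T)\times W_0 .
\end{equation}
Indeed, the trace of $u_2^f$ on $\p M_2$ is supported in $\overline{\Gamma_0}$ and vanishes for small $t$. Solve $P_1u=0$ over $M_1$ with this trace and zero initial value. By causality and approximation in the trace space of $H^{1,2}$, the functions $u$ and $u_2^f$ have the same Cauchy data on $\Gamma$. So $u$ and $u_2^f|_{W_0}$ glue to a solution of the problem that defines $u_1^f$.

\begin{lem}\label{lem:dense}
For $0<s<T$, the states $u_j^f(s)$ with $f$ supported in $(0,s)\times\omega$ are dense in $L^2(\tM_j)$. For $0<t<T$, every $\phi\in C_0^\infty(\tM_j^{\inte})$ is a limit of states $u_j^f(t)$ in $C^1_{\mathrm{loc}}$, and in $C^\infty_{\mathrm{loc}}$ in Case II.
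\end{lem}

\begin{proof}
If a function annihilates all these states at time $s$, the solution of $P_j^tv=0$ with this final value vanishes on $(0,s)\times\omega$. By unique continuation it vanishes identically, so the function is zero. By interior regularity, $U_j(t,s)\phi$ is therefore a limit of the required kind for each $s<t$. Finally, $U_j(t,s)\phi\to\phi$ in the stated topology as $s\uparrow t$. In Case I this follows from $L^p$ regularity, since $U_j(\cdot,s)\phi-\phi$ has zero initial value and its source $-1_{(s,t)}P_j\phi$ tends to zero in every $L^p$, $p<\infty$. In Case II it follows from regularity for smooth compatible data.
\end{proof}

\subsection{The matched region}

Call $(t,x)\in\tQ_1$ \emph{matched} if there are $\Phi_t(x)\in\tM_2^{\inte}$ and $\theta(t,x)\ne0$ such that
\[
u_1^f(t,x)=\theta(t,x)\,u_2^f(t,\Phi_t(x))\quad\text{for all sources }f.
\]
In Case I we also require $\Phi_t(x)=x$. By Lemma \ref{lem:dense}, $\Phi$ and $\theta$ are unique and $\Phi_t$ is injective. An open set is \emph{good} if its points are matched and $\Phi,\theta$ are continuous on it. By \eqref{eq:sts}, $(0,T)\times W_0$ is good, with $\Phi_t=\mathrm{Id}$ and $\theta=1$.

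In each time slice of the largest good set, keep the component that contains $\omega$. The union $\cW$ of these components is open. Applying unique continuation along paths in the slices, we see that a solution in $\cW$ that vanishes over $\omega$ vanishes in $\cW$. Our goal is to prove that $\cW=\tQ_1$.

In Case II, given points of $\tQ_1$ and $\tQ_2$ at the same time, there are real sources $f_0,\dots,f_n$ such that, for both $j$,
\begin{equation}\label{eq:coord}
u_j^{f_0}\ne0,\quad\text{and}\quad X_j=(u_j^{f_1},\dots,u_j^{f_n})/u_j^{f_0}\ \text{ are spatial coordinates}
\end{equation}
near the given points. Indeed, each requirement is the nonvanishing of a polynomial in the sources, and these polynomials are nonzero by Lemma \ref{lem:dense}. In Case I we use only $f_0$.

On $\cW$ we have $\theta=u_1^{f_0}/\Phi^*u_2^{f_0}$ locally, and $X_1=\Phi^*X_2$ in Case II. Thus $\theta$ has the regularity of a solution, and $\Phi_t$ is a smooth family of local diffeomorphisms. Moreover,
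\begin{equation}\label{eq:inter}
P_1\theta\Phi^*=\theta\Phi^*P_2\quad\text{in }\cW .
\end{equation}
This is clear over $W_0$. Elsewhere, the difference of the two sides contains no time derivative, has order at most one in Case I, and annihilates every $u_2^f$. It vanishes because, by Lemma \ref{lem:dense}, finitely many of these solutions span the relevant spatial jets near any point. In particular, $\Phi_t$ is a local isometry, so $J=\Phi_t^*\mu_2/\mu_1$ is bounded above and below.

Let $v_j^f$ solve $P_j^tv=f$ with zero final and boundary values. By \eqref{eq:sts} and duality, $v_1^f=v_2^f$ over $\omega$. The transpose of \eqref{eq:inter} shows that $\theta v_1^f/J$, transported by $\Phi$, solves $P_2^tv=f$. Hence unique continuation gives
\begin{equation}\label{eq:adj}
\theta\,v_1^f=J\,\Phi^*v_2^f\quad\text{in }\cW .
\end{equation}

\subsection{The kernel and its local form}

\begin{prop}\label{prop:F}
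There is a function $F(t,x;s,y)$, defined for $(t,x)\in\tQ_1$, $(s,y)\in\tQ_2$ and $s<t$, that solves $P_1F=0$ in $(t,x)$ and $P_2^tF=0$ in $(s,y)$. It satisfies $|F|\le e^{C/(t-s)}$ for $x,y$ in compact sets, and
\begin{align}
F(t,x;s,y)&=\theta(t,x)K_2(t,\Phi_tx;s,y),&&(t,x)\in\cW,\label{eq:arm1}\\
J(s,y)F(t,x;s,\Phi_sy)&=\theta(s,y)K_1(t,x;s,y),&&(s,y)\in\cW.\label{eq:arm2}
\end{align}
\end{prop}

\begin{proof}
If $f$ is supported before time $s$, then \eqref{eq:obs}, \eqref{eq:sts} and the energy estimate give
\[
\|u_1^f(t)\|_{L^2}\le e^{C/(t-s)}\|u_2^f(s)\|_{L^2}.
\]
By Lemma \ref{lem:dense}, the map $u_2^f(s)\mapsto u_1^f(t)$ extends to a bounded operator $F(t,s)$. Testing on the same states shows that
\[
F(t,s)=U_1(t,t')F(t',s')U_2(s',s),\qquad s<s'<t'<t.
\]
So $F(t,s)$ has a kernel that solves both equations and obeys the stated bound. Identity \eqref{eq:arm1} holds when tested on these states, hence everywhere. For $x\in\omega$, identity \eqref{eq:arm2} follows from \eqref{eq:arm1} and \eqref{eq:adj}. Unique continuation in $(t,x)$ extends it to all $x$.
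\end{proof}

Write points of $\R^n$ as $x=(x_1,x'')$, and put
\[
\cC=\{x_1\ge|x''|^2\},\qquad B_\rho=\{|x|<\rho\},\qquad \cU=(-\rho,\rho)\times B_\rho.
\]
We denote the principal matrix of $P_j$ by $a_j$.

\begin{prop}\label{prop:local}
Suppose that $\cW\neq\tQ_1$. Then some point $(t_0,p)\in\tQ_1$ has no good neighborhood and has the following properties. After translating $t_0$ to $0$, smooth time-dependent spatial coordinates identify a neighborhood of $(t_0,p)$, and an open subset of $\tQ_2$, with a neighborhood of $\overline\cU$. The point $(t_0,p)$ becomes the origin, neither set meets $(0,T)\times\overline\omega$, and the two charts coincide in Case I. In these coordinates:
\begin{enumerate}
\item[(a)] $a_j(0,0)=I$ and $|a_j-I|\le1/100$. Points with $x\notin\cC$ belong to $\cW$, and there $\Phi_t=\mathrm{Id}$ and $a_1=a_2$.
\item[(b)] $u_1^{f_0}$ and $u_2^{f_0}$ do not vanish on $\overline\cU$, so that $\theta$ extends to $\overline\cU$ as $u_1^{f_0}/u_2^{f_0}$. In Case II, $u_1^{f_k}=\theta u_2^{f_k}$ for $0\le k\le n$, and the spatial first jets of the $u_2^{f_k}$ form a basis at every point.
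\item[(c)] $|F|\le e^{C/(t-s)}$, and
\begin{equation}\label{eq:cross}
|F(t,x;s,y)|\le C(t-s)^{-n/2}e^{-|x-y|^2/(6(t-s))}\quad\text{if }x\notin\cC\text{ or }y\notin\cC .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Some slice of $\cW$ has a boundary point in $\tM_1^{\inte}$. In a chart around it, take a nearby point $(t_*,x_*)\in\cW$ of the same slice. For small fixed $\varrho_0$, consider the ellipsoids
\[
|x-x_*|^2/\varrho^2+(t-t_*)^2/\varrho_0^2<1,
\]
and increase $\varrho$ from $\varrho_0$ until the boundary first meets the complement of $\cW$. This gives an ellipsoid $E\subset\cW$ and a point $(t_0,p)\in\p E\setminus\cW$ at which the normal has a nonzero spatial part. This point has no good neighborhood, since otherwise it would lie in $\cW$. In particular, $p\notin W_0$.

In Case I let $p_2=p$. In Case II, $\Phi_{t_0}$ is a local isometry on the convex slice of $E$, so it has a limit $p_2\in\tM_2$ at $p$. By \eqref{eq:adj}, $u_1^fv_1^{f'}=J\Phi^*(u_2^fv_2^{f'})$ in $E$. By Lemma \ref{lem:dense} and its time reversal, we can make the left side nonzero at $(t_0,p)$. Hence $p_2\notin\p\tM_2$. Also $p_2\notin W_0$, because $\Phi_{t_0}$ is injective and is the identity on $W_0$.

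Choose sources as in \eqref{eq:coord} at $(t_0,p)$ and $(t_0,p_2)$. In Case II, identify neighborhoods of these points by $X_2^{-1}\circ X_1$. On the intersection of $E$ with a small ball about $(t_0,p)$, the set where this map equals $\Phi$ is nonempty, open and closed. So the two maps agree there. This gives (b). A common change of spatial coordinates turns $E$ into $\{x\notin\cC\}$ locally and normalizes $a_j(0,0)$. After decreasing $\rho$ we get (a), and (c) follows from Proposition \ref{prop:F} and \eqref{eq:gauss}.
\end{proof}

\section{Concentration Property of the Mixed Heat Kernel}\label{sec:conc}

We work in the coordinates of Proposition \ref{prop:local}. We absorb the density $\mu_2$ into $F$, so that integrals and transposes are taken with respect to Lebesgue measure. Put
\[
\sigma=t-s,\qquad m=\frac{t+s}2,\qquad w=x-y,\qquad z=\frac{x+y}2 .
\]
Since $\cC$ is convex, \eqref{eq:cross} holds whenever $z\notin\cC$.

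\subsection{A preliminary bound}

\begin{lem}\label{lem:interp}
There is a constant $C$ with the following property. Let $x_0\in\p\cC$, $B(x_0,\varrho)\subset B_\rho$, $0<d\le\varrho/30$ and $H\ge\varrho^2$, and let $\sigma$ be sufficiently small depending on $\varrho,d,H$. Suppose that $u$ solves $P_1u=0$ or $P_2^tu=0$ in $\{|t-t_0|<\sigma/8\}\times B(x_0,\varrho)\subset\cU$, that $|u|\le e^{H/\sigma}$, and that $|u|\le1$ for $x\notin\cC$. Then
\[
|u(t_0,x)|\le e^{CHd/(\varrho\sigma)}\quad\text{for }|x-x_0|\le d.
\]
\end{lem}

\begin{proof}
By parabolic scaling we may take $\varrho=1$. Let $B(x_*,1/4)$ be the ball that touches $\cC$ at $x_0$ from outside. Apply Proposition \ref{prop:FI} on the annulus $1/8\le|x-x_*|\le2/3$, with $\omega=\emptyset$, $\psi=1-|x-x_*|$ and $S=\sigma/16$. Then $\varphi$ is a strictly increasing function of $|x-x_*|$. Take $v=\chi(|x-x_*|)u$, where $\chi=1$ on $[\frac14-2d,\frac12]$ and $\chi$ is supported in $[\frac14-3d,\frac58]$.

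Up to powers of $\sigma$, $Pv$ is bounded by $1$ on the inner transition region and by $e^{H/\sigma}$ on the outer one. On the parabolic cylinder of radius $\sigma$ about $(t_0,x)$ we have $\varpi\le\tau\varphi(\frac14+d)/S+C\tau$. The interior estimate therefore gives
\[
|u(t_0,x)|\le C_{d,\tau}\,\sigma^{-C}e^{\tau\varphi(1/4+d)/S}\left(e^{-\tau\varphi(1/4-3d)/S}+e^{H/\sigma-\tau\varphi(1/2)/S}\right).
\]
Take $\tau$ to be a large fixed multiple of $H$.
\end{proof}

\begin{lem}\label{lem:prelim}
There is $C_1$ such that, for every sufficiently small $\ell>0$,
\begin{equation}\label{eq:prelim}
|F|\le C_\ell\exp\frac{C_1\ell^{5/4}-|w|^2/7}{\sigma}\qquad\text{if }z_1\le4\ell,\quad |t|,|s|\le\rho/2 .
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:local}(c), we may assume that $\sigma$ is small depending on $\ell$ and that $x,y\in\cC$. Then $x$ and $y$ are within $8\ell$ of $\p\cC$, and $|x|,|y|\le C\sqrt\ell$. Apply Lemma \ref{lem:interp} to $e^{-\ell/\sigma}F$ in the variables $(s,y)$, with $\varrho=\rho/2$, $d=8\ell$ and $H$ independent of $\ell$. This gives $|F(t',x';s,y)|\le e^{C\ell/(t'-s)}$ for all $x'\in B_\rho$ and all small $t'-s$.

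Now let $x_0\in\p\cC$ be nearest to $x$, and let $\varrho=\ell^{3/4}$. For $x'\in B(x_0,\varrho)\setminus\cC$ and $|t'-t|<\sigma/8$, estimate \eqref{eq:cross} gives
\[
|F(t',x';s,y)|\le\exp\big((C\ell^{5/4}-|w|^2/7)/\sigma\big).
\]
Divide $F$ by this number, and apply Lemma \ref{lem:interp} in $(t',x')$ with $H=C\ell$ and $d=8\ell$. Since $Hd/\varrho\le C\ell^{5/4}$, we obtain \eqref{eq:prelim}.
\end{proof}

\subsection{The weights and the main estimate}

Put $\zeta=z_1+m^2$. For $0\le\alpha\le1$ and $0<\varepsilon\le2$, define positive functions $\beta,R,N$ of $\zeta$ by
\begin{equation}\label{eq:R}
\zeta=\ell(\alpha+\beta+\varepsilon\log\beta),\qquad R=\ell^{9/8}\beta^{100},\qquad N=\p_\zeta\log R=\frac{100}{\ell(\beta+\varepsilon)} .
\end{equation}
We write $R_\varepsilon$ when the parameter matters. The function $\log R$ is increasing and concave in $\zeta$. Since $\p_\zeta=\frac N{100}\beta\p_\beta$, we have
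\begin{equation}\label{eq:slow}
|\p_\zeta N^{-1}|\le1/100,\qquad |\p_\zeta^k\log R|\le C_kN^k .
\end{equation}
Let
\[
\Omega=\{(m,z):\ |z|\le\rho/4,\ z_1\ge-\ell,\ \zeta\le(1+\alpha)\ell\}.
\]
On $\Omega$, the function $R_\varepsilon$ is nondecreasing in $\varepsilon$, and
\begin{equation}\label{eq:sizes}
\beta\le1,\quad \varepsilon|\log\beta|\le3,\quad N^{-1}\le3\ell/100,\quad RN\le100\,\ell^{1/8},\quad \sqrt R\,N\le C_\ell\beta^{49}.
\end{equation}
Moreover, $R_\varepsilon\to0$ as $\varepsilon\to0$ wherever $\zeta<\alpha\ell$. For $\alpha>0$ this set is a neighborhood of the origin.

\begin{thm}\label{thm:conc}
For every sufficiently small $\ell$ there are $C,\sigma_1>0$ with the following property. If $\alpha\in[0,1]$, $\varepsilon\in(0,1]$ and
\begin{equation}\label{eq:H}
|a_1-a_2|\le R_\varepsilon^{2/3}\quad\text{on }\Omega,
\end{equation}
then, for $0<\sigma_0\le\sigma_1$,
\begin{equation}\label{eq:conc}
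\frac1{\sigma_0}\int_{\sigma_0}^{2\sigma_0}\!\!\int_\Omega\int_{|w|\le\rho/4}\exp\Big(\frac{|w|^2/4-2R_\varepsilon}{\sigma}\Big)|F|^2\,dw\,dm\,dz\,d\sigma\le C\sigma_0^{-(n+1)/2}.
\end{equation}
\end{thm}

In Case I, condition \eqref{eq:H} always holds. In general it implies
\begin{equation}\label{eq:H2}
|\p_{m,z}^k(a_1-a_2)|\le C_kR_\varepsilon^{1/2}\quad\text{on }\Omega,
\end{equation}
with $C_k$ independent of $\ell,\alpha,\varepsilon$. To see this, note that a point of $\Omega$ with $z\in\cC$ is the vertex of a cone of fixed size, opening in the $-z_1$ direction, on which $\zeta$ does not exceed its value at the vertex. Each point of this cone lies in $\Omega$ or has $z\notin\cC$. So on the cone, $|a_1-a_2|$ is bounded by the value of $R_\varepsilon^{2/3}$ at the vertex. Interpolation with the $C^{4k}$ norm gives \eqref{eq:H2}.

\begin{proof}[Proof of Theorem \ref{thm:conc}]
Constants may depend on $\ell$ unless we say otherwise.

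\medskip
\textit{Step 1: Local norms.}
Let $G=\chi(w)F$, where $\chi\in C_0^\infty(B_{\rho/2})$ equals one for $|w|\le\rho/4$. A \emph{center} is a tuple $X=(\sigma_0,m_0,z_0;\varepsilon')$ with
\[
(m_0,z_0)\in\Omega,\qquad \varepsilon\le\varepsilon'\le1,\qquad 0<\sigma_0\le R_{\varepsilon'}(m_0,z_0).
\]
Let $\beta_0$, $r^2$ and $N$ denote the values of the three functions in \eqref{eq:R} at this center, and put
\[
\delta=rN,\qquad h=\sigma_0/r^2\le1 .
\]
Introduce rescaled variables by
\[
\sigma=\sigma_0\tilde\sigma,\qquad m=m_0+\frac{\sigma_0}{\delta}\tilde m,\qquad w=r\tilde w,\qquad z=z_0+\frac{\tilde z}N .
\]
In these variables,
\[
\frac{|w|^2/8-R_{\varepsilon'}}{\sigma}=\frac\phi h,\qquad \phi=\frac{|\tilde w|^2/8-\tilde R}{\tilde\sigma},\qquad \tilde R=\frac{R_{\varepsilon'}}{r^2}.
\]
Let $\cB_k=\{|\log_2\tilde\sigma|,|\tilde m|,|\tilde z|\le k\}$. Note that $\sigma_0/\delta\le\sqrt{\sigma_0}/N$. By \eqref{eq:slow}, $R_{\varepsilon'}$ and $N$ vary by bounded factors on $\cB_3$, and $\tilde R$ has bounded derivatives there. Using Lebesgue measure in the rescaled variables, define
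\[
V(X)=r^{n+1/2}\,\|e^{\phi/h}G\|_{L^2(\cB_1\times\R^n)} .
\]
We shall prove that $V$ is bounded, uniformly in $X$ and in all $\alpha,\varepsilon$ satisfying \eqref{eq:H}.

This implies \eqref{eq:conc}. Indeed, let $\sigma_0\le\sigma_1:=\ell^{9/8}e^{-300}$. At each point of $\Omega$, take $\varepsilon'=\varepsilon$ if $R_\varepsilon\ge\sigma_0$, and otherwise take $\varepsilon'\in(\varepsilon,1]$ with $R_{\varepsilon'}=\sigma_0$. The mean over $\cB_1$ of the $w$-integral in \eqref{eq:conc} is then at most $CV^2r^{-n-1}\le C\sigma_0^{-(n+1)/2}$. With this choice, $r$ and $N$ are Lipschitz functions of $\zeta$ with $|\p_\zeta N^{-1}|\le1/100$ and $|\p_\zeta\log r|\le N$. Hence boxes that meet have comparable sides, and we can cover $\Omega$ by such boxes with bounded overlap. Summation gives \eqref{eq:conc}.

\medskip
\textit{Step 2: Choice of a blow-up sequence.}
The function $V$ is bounded on three classes of centers.
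\begin{enumerate}
\item[(i)] $\beta_0\ge e^{-3}$. For small $\ell$, we have $R_{\varepsilon'}\ge\ell^{9/8}e^{-400}\ge C_1\ell^{5/4}$ on $\cB_1$. So \eqref{eq:prelim} gives $|e^{\phi/h}G|\le Ce^{-|\tilde w|^2/112}$.
\item[(ii)] $\operatorname{dist}(z_0,\cC)>1/N$. Here \eqref{eq:cross} gives $|e^{\phi/h}G|\le Cr^{-n}e^{-|\tilde w|^2/48}$.
\item[(iii)] $\sigma_0$ is bounded below. Then $r$ is bounded below and $F$ is bounded.
\end{enumerate}

Suppose that the claim fails. For each integer $\nu\ge1$ there are then $\alpha_\nu,\varepsilon_\nu$ satisfying \eqref{eq:H} and a center with $V\ge\nu$. To make the supremum of $V$ finite, we modify the weights for very small $\sigma$. Fix a smooth $\chi_1:\R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. In all the definitions of Step 1, replace $R_{\varepsilon'}$ by
\[
R_{\varepsilon'+\chi_1(\iota_\nu\log\sigma)},\qquad \varepsilon_\nu\le\varepsilon'\le1,
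\]
and likewise for $\beta$ and $N$. We choose $\iota_\nu>0$ so small that the following hold. The box with $V\ge\nu$ is unaffected. Nothing changes for $\sigma\ge\nu^{-1}\min_\Omega R_{\varepsilon_\nu}$. Every derivative of $\log\tilde R$ of order at most $\nu$ that contains $\p_{\tilde\sigma}$ is at most $1/\nu$ on each $\cB_3$.

The bounds (i)--(iii) and \eqref{eq:H2} persist. By \eqref{eq:sizes}, all centers with sufficiently small $\sigma_0$ now belong to class (i). So $\sup V$ is finite, and we choose a center $X_\nu$ with
\begin{equation}\label{eq:max}
V(X_\nu)\ge\tfrac12\sup V\ge\nu/2 .
\end{equation}
For large $\nu$ this center has $\beta_0<e^{-3}$ and $\operatorname{dist}(z_0,\cC)\le1/N$, and $\sigma_0\to0$. It follows that $|m_0|,|z_0|\le2\sqrt\ell$ and that $\cB_3$ lies over $\Omega$.

We now use the variables attached to $X_\nu$. We drop the index $\nu$ and the tildes on the variables, and we pass to subsequences freely. Put
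\[
v=V(X_\nu)^{-1}r^{n+1/2}e^{\phi/h}G,\qquad\text{so that}\quad \|v\|_{L^2(\cB_1\times\R^n)}=1 .
\]
We may assume that $h,\delta,r,1/N$ converge. We next find an open set $O\supset\cB_1$ such that
\begin{equation}\label{eq:L2}
v\text{ is bounded in }L^2(O'\times\R^n)\text{ for every }O'\Subset O .
\end{equation}

If $h\to0$, let $O$ be the interior of $\cB_2$. It is covered by boundedly many unit boxes of centers with the same $\varepsilon'$ and comparable scales. So \eqref{eq:L2} follows from \eqref{eq:max}.

If $h$ has a positive limit, then $r,\beta_0,\varepsilon',\delta,1/N$ all tend to zero by \eqref{eq:sizes}. The modification of the weights is eventually inactive on every compact subset of $\{\sigma>0\}$. Let $\vartheta=\lim\beta_0/(\beta_0+\varepsilon')$. By \eqref{eq:R}, $\tilde R$ converges to the increasing function of $z_1$ given by
\begin{equation}\label{eq:profile}
z_1=100\,\vartheta\,(\tilde R^{1/100}-1)+(1-\vartheta)\log\tilde R,\qquad 0<\tilde R<\infty .
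\end{equation}
Its domain $\mathcal I$ is $\R$ or $(-100,\infty)$. Let $O=\{\sigma>0,\ z_1\in\mathcal I\}$. A point of $O'$ with $h\sigma\le\tilde R$ is a center with parameter $\varepsilon'$. At a point with $h\sigma>\tilde R$, increase the parameter to the value $\varepsilon''$ at which equality holds. This multiplies $\beta$ by a bounded factor, so \eqref{eq:R} gives $\varepsilon'\le\varepsilon''\le C(\varepsilon'+\beta_0)$. All these centers have scales comparable to those of $X_\nu$, and on their unit boxes their weights are comparable to $e^{\phi/h}$. Again \eqref{eq:L2} follows from \eqref{eq:max}.

In both cases $\log\tilde R$ converges in $C^\infty_{\mathrm{loc}}(O)$ to a concave function of $z_1$ alone.

\medskip
\textit{Step 3: The rescaled equations and compactness.}
Put
\[
a=\tfrac12\big(a_1(t,x)+a_2(s,y)\big),\qquad b=\delta^{-1}\big(a_1(t,x)-a_2(s,y)\big).
\]
The principal parts of $\frac12h\sigma_0(P_1+P_2^t)$ and of $h\sigma_0\delta^{-1}(P_1-P_2^t)$ are
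\begin{align*}
\cP_+&=h\p_\sigma-h^2\big[a(\p_w,\p_w)+\tfrac{\delta^2}4a(\p_z,\p_z)+\tfrac{\delta^2}2b(\p_w,\p_z)\big]=:h\p_\sigma-h^2B_+(\nabla,\nabla),\\
\cP_-&=h\p_m-h^2\big[2a(\p_w,\p_z)+b(\p_w,\p_w)+\tfrac{\delta^2}4b(\p_z,\p_z)\big]=:h\p_m-h^2B_-(\nabla,\nabla),
\end{align*}
where $\nabla=\nabla_{w,z}$. On real covectors, $B_+$ lies between $0.9$ and $1.1$ times $|\xi_w|^2+\delta^2|\xi_z|^2/4$.

Compare $a_1(t,x)$ and $a_2(s,y)$ with their values at the midpoint, and use \eqref{eq:H2}. With $\n w=(1+|w|^2)^{1/2}$ and with $C$ independent of $\ell$, we obtain
\begin{equation}\label{eq:coef}
\begin{aligned}
&|a-I|\le C(\sqrt\ell+r|w|),&&|\p_wa|\le Cr,&&|\p_za|\le C/N,\\
&|b|\le C\n w/N,&&|\p_wb|\le C/N,&&|\p_zb|\le C\n w/N^2 .
\end{aligned}
\end{equation}
In the same way, all derivatives of $a$ and $\delta b$ are bounded, and all derivatives of $b$ are $\cO(\n w)$. Those that contain $\p_\sigma$ or $\p_m$ tend to zero locally uniformly. So we may assume that $a$ and $b$ converge in $C^\infty_{\mathrm{loc}}$ to limits independent of $\sigma$ and $m$.

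Let $\cQ_\pm=e^{\phi/h}\cP_\pm e^{-\phi/h}$ and
\[
\mathcal E=\n w|v|+|h\nabla_wv|+\delta|h\nabla_zv| .
\]
In the original variables the lower order terms are bounded by $C(|F|+|\nabla_{x,y}F|)$, which becomes $C\mathcal E/(hr)$ after weighting. Hence
\begin{equation}\label{eq:Qv}
|\cQ_\pm v|\le ChN^{-1}\mathcal E+\mathcal R,\qquad \|\n w^k\mathcal R\|_{L^2(O'\times\R^n)}=o(h)\ \text{ for all }k .
\end{equation}
Here $\mathcal R$ comes from derivatives of $\chi$. It is $\cO(e^{-c_0/\sigma_0})$ for some $c_0>0$, by \eqref{eq:prelim} and interior estimates, provided that $\ell$ is small.

We first bound $\mathcal E$. Let $\chi_2\in C_0^\infty(O)$ be nonnegative. Multiply $\cQ_+v$ by $\chi_2^2\n w^{2k}\bar v$, integrate by parts and take real parts. The main terms are
\[
\int\chi_2^2\n w^{2k}\Big[B_+(h\nabla v,h\nabla\bar v)+\big(-\p_\sigma\phi-B_+(\nabla\phi,\nabla\phi)\big)|v|^2\Big],
\]
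and the coefficient of $|v|^2$ is at least $|w|^2/(20\sigma^2)-C$. By \eqref{eq:Qv}, all other terms are bounded by $C\int\chi_2\n w^{2k}|v|(\mathcal E+\mathcal R)$. Therefore $\|\chi_2\n w^k\mathcal E\|\le C\|\n w^kv\|+o(1)$, where the last norm is taken over the support of $\chi_2$. Starting from \eqref{eq:L2}, induction on $k$ gives
\begin{equation}\label{eq:E}
\|\n w^k\mathcal E\|_{L^2(O'\times\R^n)}\le C\quad\text{for each $k$ and each }O'\Subset O .
\end{equation}

Since $\delta$ may tend to zero, this does not control $h\nabla_zv$. For that we use $\cQ_-$. Write $B=B_-$, $u=\chi_2v$, and
\[
Y=\p_m+2B(\nabla\phi,\nabla),\qquad \mathsf A=h(Y+\tfrac12\div Y),\qquad \mathsf S=-h^2\p_jB^{jk}\p_k+\mathsf V,
\]
where $\mathsf V=-\p_m\phi-B(\nabla\phi,\nabla\phi)$. Each of $\cQ_--\mathsf S-\mathsf A$ and $[\cQ_-,\chi_2]$ is $h$ times a first order operator in $h\nabla$, with coefficients of polynomial growth in $w$. The coefficients of $h\nabla_z$ carry a factor $\delta$, because $B^{zz}=\delta^2b/4$ and $|\p_wa|\le Cr\le C\delta$. So \eqref{eq:Qv} and \eqref{eq:E} give
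\[
2\Re(\mathsf Su,\mathsf Au)\le\|(\mathsf S+\mathsf A)u\|^2\le Ch^2 .
\]
On the other hand, integration by parts gives
\begin{align*}
\frac2h\Re(\mathsf Su,\mathsf Au)={}&\int\big(2B^{jl}\p_lY^k-Y(B^{jk})\big)\Re(h\p_ju\,h\p_k\bar u)\\
&+h\Re\int B(h\nabla u,\nabla\div Y)\,\bar u-\int Y(\mathsf V)|u|^2 .
\end{align*}
The $z$-component of $Y$ is $aw/(2\sigma)+\delta^2b\nabla_z\phi/2$. Hence the $zz$-block of the first integrand is $a^2/\sigma+\cO(\delta\n w^C)$. All the other coefficients have polynomial growth in $w$. By \eqref{eq:E}, the right side is at least $c_0\|h\nabla_zu\|^2-C\|h\nabla_zu\|-C$. Thus $\|h\nabla_zu\|\le C$.

Now multiply $v$ by a cutoff in all variables. The result $u$ is bounded in $L^2$ together with $h\nabla u$. By \eqref{eq:Qv}, both $h\p_\sigma u$ and $h\p_mu$ have the form $u_0+h\nabla\cdot u_1$ with $u_0,u_1$ bounded in $L^2$. Let $\xi'$ and $\xi''$ be the semiclassical Fourier variables dual to $(w,z)$ and to $(\sigma,m)$. With the unitary semiclassical Fourier transform, we obtain
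\begin{equation}\label{eq:tight}
\int(|\xi'|+|\xi''|)|\hat u|^2\le C\int\big(\n{\xi'}^2+|\xi''|^2\n{\xi'}^{-2}\big)|\hat u|^2\le C .
\end{equation}
By \eqref{eq:E} and \eqref{eq:tight}, no mass of $v$ escapes to large $w$ or to large semiclassical frequencies.

\medskip
\textit{Step 4: The case $h\to0$.}
By Step 3, $v$ has a nonzero semiclassical defect measure $\mu$, see \cite[Chapter 5]{Zworski}. Let $p_\pm$ be the limiting symbols of $\cP_\pm$, with $\eta$ standing for $h\p$. By \eqref{eq:Qv}, on the support of $\mu$ we have
\[
p_+=p_-=0\quad\text{at}\quad\eta=i\xi-d\phi .
\]
Fix a point of this support. Move the centers to its $(\sigma,m,z)$-coordinates. Along a subsequence, this changes the variables by convergent affine maps, and it multiplies $h$ and $\cP_\pm$ by factors with positive limits. So we may assume that the point has $\sigma=1$, $m=0$ and $z=0$. There
\[
\Re\eta_w=-w/4,\qquad \Re\eta_z=e_1,\qquad \Re\eta_\sigma=|w|^2/8-1 .
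\]

For $\kappa\in\C$, let $p=\kappa p_+-p_-$ and $\cQ=\kappa\cQ_+-\cQ_-$. The limiting principal symbol of $(2h)^{-1}[\cQ^*,\cQ]$ is
\[
\mathfrak L=\phi''(Z,\bar Z)-\Re(\bar Z\cdot\p p),\qquad Z=\p_\eta p,
\]
where $\p p$ is the derivative in the base variables at fixed $\eta$. We claim that $\mathfrak L>0$ at our point for a suitable $\kappa$. In the proof of this claim all constants are independent of $\ell$.

Put $\gamma=\ell^{1/8}$ and $L=1+\delta$. By \eqref{eq:sizes}, $L^2/N\le C\gamma$ and $rL\le C\gamma$. The equation $\Re p_+=0$ reads
\[
B_+(\Im\eta,\Im\eta)=B_+(\Re\eta,\Re\eta)+1-|w|^2/8 .
\]
Together with \eqref{eq:coef}, it gives
\[
|w|+|\eta_w|+\delta|\eta_z|\le CL,\qquad |a-I|\le C\gamma,\qquad |b|\le C\gamma/L .
\]
We have $Z_\sigma=\kappa$ and
\[
Z_w=2a\eta_z+2b\eta_w-\kappa\big(2a\eta_w+\tfrac{\delta^2}2b\eta_z\big),\qquad
Z_z=2a\eta_w+\tfrac{\delta^2}2b\eta_z-\tfrac{\kappa\delta^2}2\big(a\eta_z+b\eta_w\big).
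\]
Choose $\kappa$ so that $Z_{z_1}=Z_\sigma$. The number $D=1+\delta^2\eta_{z_1}/2$ satisfies $\Re D=1+\delta^2/2\ge L^2/3$. So for small $\ell$ this linear equation is solvable, and
\[
\kappa=\kappa_0+\cO(\gamma/L),\qquad \kappa_0=2\eta_{w_1}/D=\cO(1/L).
\]
Put $\Xi=\eta_z+\kappa_0\bar\eta_w$. Since $\bar\eta_{w_1}=\bar\kappa_0\bar D/2$, we have
\[
|\Xi|\ge\Re\Xi_1=1+\tfrac12|\kappa_0|^2\Re D\ge1+\tfrac12|\kappa_0|^2 .
\]
It follows that $|\kappa_0|^2\le|\Xi|^2/2$ and $1\le|\eta_z|\le C|\Xi|$. Since $w=-4\Re\eta_w$, we also have $Z_w-wZ_\sigma=2\Xi+\cO(\gamma|\Xi|)$. Using the concavity of $\log\tilde R$, we find
\begin{align*}
\phi''(Z,\bar Z)&=\tfrac14|Z_w-wZ_\sigma|^2-|Z_{z_1}-Z_\sigma|^2-|Z_\sigma|^2-(\log\tilde R)''|Z_{z_1}|^2\\
&\ge(\tfrac12-C\gamma)|\Xi|^2 .
\end{align*}
Next, $p$ is affine in $a$ and $b$, with coefficients $\cO(L|\Xi|)$ and $\cO(L^2)$ respectively. Moreover, $|Z_w|\le C|\Xi|$ and $|Z_z|\le CL$. So \eqref{eq:coef} yields
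\[
|\bar Z\cdot\p p|\le C|\Xi|\Big(rL|\Xi|+\frac{L^2}N\Big)+CL\Big(\frac{L|\Xi|}N+\frac{L^3}{N^2}\Big)\le C\gamma|\Xi|^2 .
\]
This proves the claim for small $\ell$.

Let $\psi$ be a compactly supported phase space cutoff that equals one at our point and is supported where $\mathfrak L>0$. Put $u=\operatorname{Op}_h(\psi)v$, using a quantization whose kernel is compactly supported near the base point. By \eqref{eq:Qv} and \eqref{eq:E}, $\|\cQ u\|=\cO(h)$. Hence
\[
\cO(h^2)=\|\cQ u\|^2\ge([\cQ^*,\cQ]u,u)=2h\Big(\int|\psi|^2\mathfrak L\,d\mu+o(1)\Big).
\]
The integral is positive, which is a contradiction.

\medskip
\textit{Step 5: The case where $h$ has a positive limit.}
By \eqref{eq:E} and \eqref{eq:tight}, $v$ converges strongly in $L^2(O'\times\R^n)$ for every $O'\Subset O$. Write the limit as $e^{\phi/h}U$. Then $U\ne0$. Here $b,\delta,1/N\to0$, and $a$ tends to a constant positive definite matrix. So \eqref{eq:Qv} gives
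\[
\p_\sigma U=h\,a(\p_w,\p_w)U,\qquad \p_mU=2h\,a(\p_w,\p_z)U\qquad\text{in }O\times\R^n .
\]
For $\xi\in\R^n$, the moments $I_k=\int(\xi\cdot w)^kU\,dw$ therefore satisfy
\begin{equation}\label{eq:mom}
\p_\sigma I_k=hk(k-1)a(\xi,\xi)I_{k-2},\qquad \p_mI_k=-2hk\,(a\xi)\cdot\nabla_zI_{k-1}.
\end{equation}
Apply \eqref{eq:max} to the center with parameter $\varepsilon'$ and coordinates $(\tilde R/h,m,z)$, and pass to the limit. The mean of $\int e^{|w|^2/(4h\sigma)}|U|^2dw$ over its unit box is at most $C\tilde R(z_1)^{-(n+1)/2}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:mombd}
\text{the mean of }|I_k|^2\text{ over this box is at most }C_{k,\xi}\,\tilde R(z_1)^{k-1/2}.
\end{equation}
The constant does not depend on $m$ or $z$. The sides of the box depend only on $z_1$, and its radius in $z$ is at most one when $z_1\le0$.

Suppose that all moments of order less than $k$ vanish. By \eqref{eq:mom}, $I_k$ depends only on $z$, while $I_{k+1}$ is independent of $\sigma$ and affine in $m$. The bound \eqref{eq:mombd} for $I_{k+1}$ is uniform in $m\in\R$. Hence $(a\xi)\cdot\nabla_zI_k=0$.

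If $k=0$, this says that $I_0$ is constant, and letting $\tilde R\to\infty$ in \eqref{eq:mombd} gives $I_0=0$. If $k\ge1$ and $(a\xi)_1\ne0$, then $I_k$ is constant along lines that cross all the hyperplanes $\{z_1=\mathrm{const}\}$ in $\{z_1\in\mathcal I\}$. Move a unit ball of one hyperplane along these lines, and cover it with bounded overlap by the boxes in \eqref{eq:mombd}. By \eqref{eq:profile} we may let $\tilde R\to0$, which gives $I_k=0$. By continuity in $\xi$, this holds for every $\xi$.

Thus all moments of $U$ vanish. Because of its Gaussian decay, the Fourier transform of $U$ in $w$ is entire, so $U=0$. This contradiction completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}\label{sec:proof}

Suppose that $\cW\ne\tQ_1$, and use the coordinates of Proposition \ref{prop:local}. We shall show that $u_1^f=\theta u_2^f$, for all $f$, in a fixed neighborhood of the origin. That neighborhood is then good, which contradicts Proposition \ref{prop:local}.

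\subsection{Local transfer of solutions}

The smooth function $a_1-a_2$ vanishes for $x\notin\cC$, so $|a_1-a_2|\le Cx_1^{100}$ near the origin. At points of $\Omega$ where $\beta\ge\alpha$ we have $x_1\le\zeta\le2\ell\beta$. We can therefore fix $\ell$ so small that Theorem \ref{thm:conc} applies and, for all $\alpha$ and $\varepsilon$,
\begin{equation}\label{eq:flat}
|a_1-a_2|\le\tfrac12R_\varepsilon^{2/3}\quad\text{at points of $\Omega$ where $x\notin\cC$ or }\beta\ge\alpha .
\end{equation}
In particular, \eqref{eq:H} holds when $\alpha=0$.

Put $D_k=\{|t|<k\ell',\ |x|<k\ell'\}$. Choose first $\ell'$ and then $\varepsilon_1$ so small that, for all $\alpha\in[0,1]$ and $\varepsilon\le\varepsilon_1$, we have $D_4\subset\Omega\cap\{\zeta<\ell/2\}$ and
\begin{equation}\label{eq:small}
R_\varepsilon\le\ell'^2/100,\qquad |\nabla_{m,z}\sqrt{R_\varepsilon}|\le1/10\qquad\text{on }D_4 .
\end{equation}
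This is possible by \eqref{eq:sizes}, because $\beta\le6\ell'/\ell$ on $D_4$ for small $\varepsilon_1$.

\begin{lem}\label{lem:transfer}
Let $k=1$ in Case I and $k=2$ in Case II. If $\varepsilon\le\varepsilon_1$ and \eqref{eq:H} holds, then for every source $f$ and every $\sigma_0\le\min(\sigma_1,\ell'/2)$,
\[
\|u_1^f-\theta u_2^f\|_{L^2(D_1\cap\{R_\varepsilon\le\sigma_0\})}\le C_f\,\sigma_0^{k/2-1/4},
\]
with $C_f$ independent of $\alpha$, $\varepsilon$ and $\sigma_0$.
\end{lem}

\begin{proof}
Apply \eqref{eq:conc} with $\alpha=0$ and $\varepsilon=\varepsilon_1$. By \eqref{eq:small} and interior estimates in both variables, $|F|\le Ce^{-c_0/\sigma}$ when $(t,x)\in D_1$, $(s,y)\in D_3$ and $|y|\ge2\ell'$. For such $(s,y)$, the extension of $F$ by zero to $t\le s$ solves $P_1F=0$ in $D_1$.

Take $\chi\in C_0^\infty(D_3)$ equal to one on $D_2$. The function $P_2(\chi u_2^f)$ is bounded and vanishes on $D_2$. Hence
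\[
\tilde u(t,x)=\iint_{s<t}F(t,x;s,y)\,P_2(\chi u_2^f)(s,y)\,dy\,ds
\]
solves $P_1\tilde u=0$ in $D_1$. For $x\notin\cC$, identity \eqref{eq:arm1} gives $\tilde u=\theta\chi u_2^f=u_1^f$. By unique continuation, $\tilde u=u_1^f$ in $D_1$.

The part of the integral with $s>t-\sigma$ is $\cO(e^{-c_0/\sigma})$ for $\sigma\le\ell'$. Integrate by parts in the remaining part, using $P_2^tF=0$, and average in $\sigma$. With
\[
\mathcal Tu(t,x)=\frac1{\sigma_0}\int_{\sigma_0}^{2\sigma_0}\!\!\int F(t,x;t-\sigma,y)(\chi u)(t-\sigma,y)\,dy\,d\sigma,
\]
we obtain
\begin{equation}\label{eq:T}
\mathcal Tu_2^f=u_1^f+\cO(e^{-c_0/(2\sigma_0)})\quad\text{in }D_1 .
\end{equation}

For $(t,x)\in D_1$, let $\sum_i\lambda_i(t,x)u_2^{f_i}$ be the combination that has the same spatial jet of order $k-1$ as $u_2^f$ at $(t,x)$. Here $i=0$ in Case I and $0\le i\le n$ in Case II. By Proposition \ref{prop:local}(b), the $\lambda_i$ are bounded and $\sum\lambda_iu_1^{f_i}=\theta u_2^f$ at $(t,x)$. Also,
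\[
\Big|u_2^f(s,y)-\sum_i\lambda_i(t,x)u_2^{f_i}(s,y)\Big|\le C_f(|w|+\sqrt\sigma)^k .
\]
Applying \eqref{eq:T} to $f$ and to the $f_i$, and then the Cauchy--Schwarz inequality, we get
\[
|u_1^f-\theta u_2^f|^2(t,x)\le C_f\,\sigma_0^{k+n/2}\,\frac1{\sigma_0}\int_{\sigma_0}^{2\sigma_0}\!\!\int_{|y|<3\ell'}e^{|w|^2/(8\sigma)}|F|^2dy\,d\sigma+C_fe^{-c_0/\sigma_0}.
\]
If $R_\varepsilon(t,x)\le\sigma_0$, then \eqref{eq:small} gives $2R_\varepsilon(m,z)\le|w|^2/8+C\sigma_0$. So we may integrate over these $(t,x)$ and use \eqref{eq:conc}. The result is at most $C_f\sigma_0^{k-1/2}$.
\end{proof}

\subsection{Recovery of the convection term and the density coefficient}

In Case I, \eqref{eq:H} always holds. Take $\alpha=1$, so that $R_\varepsilon\to0$ uniformly on $D_1$ as $\varepsilon\to0$. Letting first $\varepsilon\to0$ and then $\sigma_0\to0$ in Lemma \ref{lem:transfer}, we obtain $u_1^f=\theta u_2^f$ in $D_1$. This is the desired contradiction, so $\cW=\tQ_1$.

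Now \eqref{eq:inter} holds in $Q$. Comparing it with \eqref{eq:gauge}, first in order one and then in order zero, gives \eqref{eq:concl}. Hence $\log|\theta|$ has a bounded space-time gradient. It follows that $\theta$ extends to a nowhere vanishing Lipschitz function on $\overline Q$, and that $d\theta=\theta(A^{(2)}-A^{(1)})\in W^{1,\infty}(Q)$. By continuity from $W_0$, we have $\theta=1$ over $\Gamma_0$.

The equations \eqref{eq:concl} determine $\theta$ up to a constant factor, so $\theta$ does not change when $\Gamma_0$ is enlarged. Exhausting $\Gamma$, we get $\theta=1$ on $(0,T)\times\Gamma$. This proves Theorem \ref{thm:1}. \qed

\subsection{Recovery of the metric}

In Case II we must verify \eqref{eq:H}, and we do so by a bootstrap modeled on that of \cite{OA1}. We claim that, if $\alpha>0$ is small enough, then for every $\varepsilon\le\varepsilon_1$ condition \eqref{eq:H} implies
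\begin{equation}\label{eq:improved}
|a_1-a_2|\le\tfrac12R_\varepsilon^{2/3}\quad\text{on }\Omega .
\end{equation}

By \eqref{eq:flat}, it suffices to consider $(t,x)\in\Omega$ with $x\in\cC$ and $\beta<\alpha$. There $\zeta\le2\ell\alpha$. So the point is within $C\sqrt\alpha$ of the origin, and $\sigma_0:=R_\varepsilon(t,x)\le\alpha^{100}$. As in the proof of \eqref{eq:H2}, it is the vertex of a cone of fixed size contained in $D_1\cap\{R_\varepsilon\le\sigma_0\}$. On this cone, interpolate between the $L^2$ bound $C_f\sigma_0^{3/4}$ of Lemma \ref{lem:transfer} and a high $C^k$ norm of the fixed smooth function $u_1^f-\theta u_2^f$. The derivatives of this function of order at most two at $(t,x)$ are then bounded by $C_f\sigma_0^{7/10}$. Consequently,
\[
(\theta^{-1}P_1\theta-P_2)u_2^f=\theta^{-1}P_1(\theta u_2^f-u_1^f)=\cO(\sigma_0^{7/10})\quad\text{at }(t,x).
\]
The operator on the left contains only spatial derivatives, and its principal matrix is $a_2-a_1$. By Lemma \ref{lem:dense}, finitely many fixed solutions $u_2^f$ span the spatial second jets near the origin. Thus $|a_1-a_2|(t,x)\le C\sigma_0^{7/10}$, with $C$ independent of $\alpha$ and $\varepsilon$. Since $7/10>2/3$, this proves \eqref{eq:improved} for small $\alpha$.

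Fix such an $\alpha$ with $\alpha\le e^{-3/\varepsilon_1}$. For $\varepsilon=\varepsilon_1$ we have $\beta\ge\alpha$ on $\Omega$ by \eqref{eq:sizes}, so \eqref{eq:H} holds by \eqref{eq:flat}. The set of $\varepsilon\in(0,\varepsilon_1]$ for which \eqref{eq:H} holds is closed, and it is open by \eqref{eq:improved}. Hence it is the whole interval. Letting $\varepsilon\to0$ and then $\sigma_0\to0$ in Lemma \ref{lem:transfer} gives $u_1^f=\theta u_2^f$ in $D_1\cap\{\zeta<\alpha\ell\}$. This is the desired contradiction, so $\cW=\tQ_1$.

Exchanging the two operators shows that $\Phi_t$ maps $\tM_1^{\inte}$ onto $\tM_2^{\inte}$. It is the identity on $W_0\cup\Gamma_0$, so it restricts to an isometry from $(M_1^{\inte},g_1(t))$ onto $(M_2^{\inte},g_2(t))$. This isometry extends to the metric completions and preserves the distance to the boundary. In boundary normal coordinates it therefore has the form $(x',x_n)\mapsto(\varphi_t(x'),x_n)$. The map $\varphi_t$ can be read off on an interior level set of $x_n$. So $\Phi$ and its inverse are smooth up to the boundary, jointly in $(t,x)$.

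The function $\theta$ is real, nowhere zero, and equal to one over $\Gamma_0$, hence positive. By \eqref{eq:inter}, identity \eqref{eq:first} holds in the interior, and it shows that $\log\theta$ is smooth up to the boundary. This gives \eqref{eq:concl2}.

Finally, an isometry of connected manifolds is determined by its restriction to an open part of the boundary, and $\theta$ is then determined by \eqref{eq:first} and its values there. So $\Phi$ and $\theta$ do not change when $\Gamma_0$ is enlarged. Exhausting $\Gamma$ gives $\Phi_t|_\Gamma=\mathrm{Id}$ and $\theta=1$ on $(0,T)\times\Gamma$. This proves Theorem \ref{thm:2}. \qed

\begin{thebibliography}{99}

\bibitem{Buisson} L.~Buisson. Recovery of coefficients for a convection-diffusion equation from partial data. arXiv:2607.13778, 2026.

\bibitem{CK} B.~Canuto and O.~Kavian. Determining coefficients in a class of heat equations via boundary measurements. \emph{SIAM J. Math. Anal.}, 32:963--986, 2001.

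\bibitem{CaK} P.~Caro and Y.~Kian. Determination of convection terms and quasilinearities appearing in diffusion equations. arXiv:1812.08495, 2018.

\bibitem{CJLT} L.~Chen, Y.~Jiang, H.~Liu, and L.~Tao. Determining Schr\"odinger potentials on Riemannian manifolds. arXiv:2609.18711, 2026.

\bibitem{ChK} M.~Choulli and Y.~Kian. Logarithmic stability in determining the time-dependent zero order coefficient in a parabolic equation from a partial Dirichlet-to-Neumann map. Application to the determination of a nonlinear term. \emph{J. Math. Pures Appl.}, 114:235--261, 2018.

\bibitem{DKN} T.~Daud\'e, N.~Kamran, and F.~Nicoleau. Non-uniqueness results for the anisotropic Calder\'on problem with data measured on disjoint sets. \emph{Ann. Inst. Fourier}, 69:119--170, 2019.

\bibitem{Davies} E.~B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.}, 109:319--333, 1987.

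\bibitem{Fei} A.~Feizmohammadi. An inverse boundary value problem for isotropic nonautonomous heat flows. \emph{Math. Ann.}, 388:1569--1607, 2024.

\bibitem{FKU} A.~Feizmohammadi, Y.~Kian, and G.~Uhlmann. Partial data inverse problems for reaction-diffusion and heat equations. arXiv:2406.01387, 2024.

\bibitem{FG} E.~Fern\'andez-Cara and S.~Guerrero. Global Carleman inequalities for parabolic systems and applications to controllability. \emph{SIAM J. Control Optim.}, 45:1395--1446, 2006.

\bibitem{FI} A.~V. Fursikov and O.~Yu. Imanuvilov. \emph{Controllability of Evolution Equations}. Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{Isakov} V.~Isakov. Completeness of products of solutions and some inverse problems for PDE. \emph{J. Differential Equations}, 92:305--316, 1991.

\bibitem{KKLM} A.~Katchalov, Y.~Kurylev, M.~Lassas, and N.~Mandache. Equivalence of time-domain inverse problems and boundary spectral problems. \emph{Inverse Problems}, 20:419--436, 2004.

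\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov, and N.~N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. American Mathematical Society, 1968.

\bibitem{LLS} M.~Lassas, T.~Liimatainen, and M.~Salo. The Poisson embedding approach to the Calder\'on problem. \emph{Math. Ann.}, 377:19--67, 2020.

\bibitem{LU} J.~M. Lee and G.~Uhlmann. Determining anisotropic real-analytic conductivities by boundary measurements. \emph{Comm. Pure Appl. Math.}, 42:1097--1112, 1989.

\bibitem{LM} J.-L. Lions and E.~Magenes. \emph{Non-Homogeneous Boundary Value Problems and Applications}, volume II. Springer, 1972.

\bibitem{LP} B.~Liu and A.~Purohit. Recovery of time-dependent coefficients for the convection-diffusion equation on conformally transversally anisotropic manifolds from partial data. arXiv:2608.04970, 2026.

\bibitem{MPV} R.~K. Mishra, A.~Purohit, and M.~Vashisth. Inverse problem for a time-dependent convection-diffusion equation in admissible geometries. \emph{Res. Math. Sci.}, 12:75, 2025.

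\bibitem{OA1} OpenAI. Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch. Preprint, github.com/openai/math, September 24, 2026.

\bibitem{OA2} OpenAI. Determination of a metric and a unitary connection from one boundary patch. Preprint, github.com/openai/math, October 5, 2026.

\bibitem{SV} S.~K. Sahoo and M.~Vashisth. A partial data inverse problem for the convection-diffusion equation. \emph{Inverse Probl. Imaging}, 14:53--75, 2020.

\bibitem{SS} J.-C. Saut and B.~Scheurer. Unique continuation for some evolution equations. \emph{J. Differential Equations}, 66:118--139, 1987.

\bibitem{Zheng} Y.~Zheng. Inverse problem for a parabolic equation on admissible manifolds from partial lateral boundary and final-time data. arXiv:2612.12739, 2026.

\bibitem{ZDJ} Y.~Zheng, Z.~Duan, and S.~Jing. Time-dependent potential recovery from local data on conformally transversally anisotropic manifolds. arXiv:2608.09161, 2026.

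\bibitem{Zworski} M.~Zworski. \emph{Semiclassical Analysis}. Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}
\end{document}
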